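\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.3in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\cN}{\mathcal{N}_G}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\sa}{\mathrm{Sa}}
\newcommand{\rmB}{\mathrm{B}}
\newcommand{\wh}{\widehat}
\renewcommand{\phi}{\varphi}

\title{Functionally balanced topological groups are balanced}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
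\maketitle

\begin{abstract}
A topological group is \emph{balanced}, or SIN, if its left and right
uniformities agree. It is \emph{functionally balanced} if these uniformities
have the same bounded uniformly continuous real functions. Itzkowitz's problem
asks whether the two properties coincide. We prove that they do, for all
topological groups. Equivalently, a group acts continuously on its greatest
ambit by right translations exactly when it is SIN.

The proof uses a dichotomy resembling one which Basso and Zucker use to remove countability
assumptions from theorems about Polish groups. We run the dichotomy at an
arbitrary cardinal and extract a rigid configuration from each of its two sides.
As a second application, we extend Hjorth's oscillation theorem from Polish
groups to all groups of density below $\aleph_\omega$.
\end{abstract}

\section{Introduction}

The subject of this paper is the relation between the two one-sided uniform
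structures of a topological group, and how much of that relation is visible in
the Samuel compactification. Conventions are collected in
Section~\ref{Section:Background}.

A topological group $G$ is \emph{balanced}, or \emph{SIN}, if its identity has a
base of conjugation-invariant neighborhoods. This is the same as saying that the
left and right uniformities of $G$ are equal \cite{RD}. Abelian, precompact, and
discrete groups are SIN, while $S_\infty$ and the affine group of the line are
not. One calls $G$ \emph{functionally balanced} if every bounded left uniformly
continuous function $G\to\mathbb{R}$ is right uniformly continuous. SIN groups
clearly have this property. The converse is not formal, since distinct
uniformities on a set can have the same bounded uniformly continuous functions.
Whether it holds is known as \emph{Itzkowitz's problem}. It goes back to
\cite{Itz}, and Bouziad and Troallic survey it in \cite{BT_Problems}.

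The answer is known to be positive under various additional hypotheses. These
include local compactness (see Milnes \cite{Milnes}), metrizability and almost
metrizability (Protasov \cite{Protasov}), being a quasi-$k$-space (Troallic
\cite{Troallic}), local connectedness (Megrelishvili, Nickolas, and Pestov
\cite{MNP}), and finite exponent (Bouziad and Bareche \cite{BB}). Protasov and
Saryev \cite{PS} recast functional balance as a property of the subsets of $G$.
The work closest to ours is \cite{BT}, which studies when conjugation by the
members of a uniformly discrete subset of a functionally balanced group is
equicontinuous. We know of no solution in general, although our knowledge of the
most recent literature on the problem may be incomplete.

Our approach has parallels in the work of Basso and Zucker \cite{BZ} on universal
minimal flows. They carry theorems about Polish groups over to arbitrary groups
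in two steps. The first is a dichotomy at each neighborhood $U$ of the identity:
either a flow has many open sets which $U$ cannot move onto one another, or it
is made of few pieces on which $U$ acts transitively in an approximate sense.
The second is to witness the property under study by a combinatorial
\emph{certificate} whose validity is absolute, so that the cardinality of the
group stops mattering. For tameness, their certificate is the well-foundedness
of a tree.

Itzkowitz's problem has the same shape. Every group becomes metrizable in some
forcing extension, and being SIN is absolute. Hence a non-SIN group acquires a
function which is uniformly continuous on only one side, and \textbf{the problem
is to find a certificate of this in the ground model}. One can also ask the
following questions:
\begin{itemize}
\item Does the dichotomy have a version in which ``few'' means fewer than a
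given infinite cardinal?
\item Does each side of it produce subsets of $G$ rigid enough to detect a
failure of SIN?
\end{itemize}
Both have positive answers, given in the proof of our main result
(Theorem~\ref{Thm:Main}).

\begin{theorem*}
Every functionally balanced topological group is SIN.
\end{theorem*}

The proof is
self-contained and takes place in ZFC. We describe its three ingredients, and
then a further application.
\vspace{3mm}

\noindent
\textbf{The dichotomy and labels:} In a functionally balanced group, left
translation by a small enough element nearly preserves any given set. We must
upgrade this from one set to all points at once. Section~\ref{Section:Dichotomy}
shows that a large neighborhood of the identity either meets many double cosets
$SgS$, for a small neighborhood $S$, or contains elements $g$ with $Sg$ large.
In the first case, we tag each point of a net by a nearby point whose relative
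position identifies it.
\vspace{3mm}

\noindent
\textbf{Well-founded certificates:} In the second case, the relation
$y\in xSg$ behaves like a directed graph of large out-degree. In
Section~\ref{Section:Trees} we use it to hang a well-founded tree from each point
of a net, giving different ranks to different points. An element which nearly
preserves the resulting forest must nearly fix every root. Obtaining rigidity
from well-foundedness is a classical idea; compare \cite{VPH}.
\vspace{3mm}

\noindent
\textbf{Singular cardinals:} At a singular cardinal, neither construction need
suffice alone. We then build one forest for each term of a cofinal sequence and
use labels to keep the forests from being confused. This is done in
Section~\ref{Section:Main}.
\vspace{3mm}

\noindent
\textbf{Oscillation stability:} Kechris, Pestov, and Todor\v{c}evi\'c \cite{KPT}
asked whether a non-trivial topological group can be oscillation stable. Hjorth
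\cite{Hjorth} showed that a Polish group cannot; see also \cite{Melleray}. In
Section~\ref{Section:Osc}, the same division into large and small sets $Sg$ gives
Hjorth's conclusion for all groups of density below $\aleph_\omega$. This second
result is only partial, and we do not settle their question in general.

\section{Background}
\label{Section:Background}

\subsection{Topological groups}

Groups are Hausdorff. Given a topological group $G$ with identity $e_G$, we write
$\cN$ for the set of \emph{symmetric} open neighborhoods of $e_G$. A function
$f\colon G\to\mathbb{R}$ is \emph{left uniformly continuous} if for each
$\epsilon>0$ there is $U\in\cN$ with $|f(xu)-f(x)|<\epsilon$ for all $x\in G$
and $u\in U$. It is \emph{right uniformly continuous} if the same holds with
$ux$ in place of $xu$. Composing with inversion exchanges the two notions.

A continuous semi-norm $\sigma$ on $G$ gives a left-invariant pseudometric
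$d_\sigma(x,y)=\sigma(x^{-1}y)$. We write $\rmB_\sigma(r)=\{g:\sigma(g)<r\}$. By
the Birkhoff--Kakutani construction, each $U\in\cN$ contains $\rmB_\sigma(1)$ for
some continuous semi-norm $\sigma$.

The \emph{Samuel compactification} or \emph{greatest ambit} $\sa(G)$ is the
Gelfand spectrum of the algebra of bounded right uniformly continuous functions.
The \emph{Roelcke compactification} is the spectrum of the subalgebra of those
functions which are also left uniformly continuous.

\begin{defin}
Fix $A\subseteq G$ and $U\in\cN$.
\begin{itemize}
\item $\cov(A,U)$ is the least size of a set $P\subseteq G$ with
$A\subseteq PU$. It is unchanged by left translation of $A$.
\item $A$ is \emph{$U$-separated} if $y\notin xU$ for all distinct $x,y\in A$.
\item $A$ is \emph{$U$-apart} if $y\notin UxU$ for all distinct $x,y\in A$. It
is \emph{apart} if it is $U$-apart for some $U\in\cN$.
\end{itemize}
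\end{defin}

Since $U$ is symmetric, the last two conditions are symmetric in $x$ and $y$.

\subsection{Neutral sets and thin sets}

\begin{defin}
A set $A\subseteq G$ is \emph{neutral} if for every $U\in\cN$ there is $V\in\cN$
with $VA\subseteq AU$. Given $U\in\cN$, it is \emph{$U$-thin} if there is
$V\in\cN$ with $Vx\subseteq xU$ for every $x\in A$. It is \emph{thin} if it is
$U$-thin for every $U\in\cN$.
\end{defin}

Thus $G$ is SIN iff $G$ is a thin subset of itself. Finite sets are thin. We also
note that
\begin{equation}
\label{Eq:Fatten}
\text{if $P$ is $U$-thin, then $PU$ is $U^3$-thin,}
\end{equation}
because $(pu)^{-1}v(pu)=u^{-1}(p^{-1}vp)u$.

\begin{fact}[\cite{PS}]
\label{Fact:Neutral}
Every subset of a functionally balanced group is neutral.
\end{fact}

\begin{proof}
Fix a non-empty $A\subseteq G$ and $U\in\cN$, and choose $\sigma$ with
$\rmB_\sigma(1)\subseteq U$. The function $f(x)=\min\{1,d_\sigma(x,A)\}$ is left
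uniformly continuous, hence right uniformly continuous. As $f$ vanishes on $A$,
there is $V\in\cN$ with $f<1$ on $VA$. So $VA\subseteq AU$.
\end{proof}

The next reduction is of a familiar kind (compare \cite{Protasov,BT}), and we
claim no novelty for it.

\begin{lemma}
\label{Lem:Local}
Suppose that every subset of $G$ is neutral and that some $V_0\in\cN$ is thin.
Then $G$ is SIN.
\end{lemma}

\begin{proof}
Fix $U\in\cN$. Let $D\subseteq G$ be maximal such that $b\notin V_0aU$ for
distinct $a,b\in D$. Then $G=V_0DU$. Find $V\in\cN$ with $V\subseteq V_0$ and
$VD\subseteq DU$. Given $v\in V$ and $a\in D$, write $va=bu$ with $b\in D$ and
$u\in U$. Then $b\in V_0aU$, so $b=a$. Hence $a^{-1}Va\subseteq U$ for every
$a\in D$.

Since $V_0$ is thin, there is $V'\in\cN$ with $x^{-1}V'x\subseteq V$ for all
$x\in V_0$. For $g=xau\in V_0DU$, we obtain
$g^{-1}V'g\subseteq u^{-1}a^{-1}Vau\subseteq U^3$.
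\end{proof}

\section{Apart sets and large orbits}
\label{Section:Dichotomy}

This section gives our dichotomy and then deals with its
first side.

\subsection{The dichotomy}

In \cite[Section 5]{BZ}, a $G$-space is called \emph{$G$-finite} if, for each
$U\in\cN$, any family of non-empty open sets with pairwise disjoint
$U$-saturations is finite. Apart sets correspond to such families of balls for
the action of $G$ on the spaces $(G,d_\sigma)$. We need to measure their size
near the identity.

\begin{defin}
\label{Def:Large}
Let $\kappa\geq 1$ be a cardinal and $\lambda$ an infinite cardinal.
\begin{itemize}
\item $G$ \emph{has $\kappa$ labels} if every $W\in\cN$ contains an apart set of
size $\kappa$.
\item $G$ is \emph{locally $\lambda$-large} if for every $W\in\cN$ there is
$U\in\cN$ with $\cov(W,U)\geq\lambda$.
\item A pair $(S,T)$ of members of $\cN$ is \emph{admissible} if
$S^4\subseteq T$.
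\end{itemize}
\end{defin}

Every group has one label.

\begin{lemma}
\label{Lem:Dichotomy}
Suppose $G$ is locally $\lambda$-large, and fix $W,U\in\cN$. There are an
admissible pair $(S,T)$ with $S\subseteq U$ and an $S$-apart set $D\subseteq W$
such that
\[
\sum_{g\in D}\cov(Sg,T)\geq\lambda.
\]
\end{lemma}

\begin{proof}
Find $U_1\in\cN$ with $\cov(W,U_1)\geq\lambda$. Choose $T\in\cN$ with
$T^2\subseteq U_1$, and then $S\in\cN$ with $S\subseteq U$ and $S^4\subseteq T$.
Let $D$ be a maximal $S$-apart subset of $W$, so that $W\subseteq SDS$. If
$Sg\subseteq PT$, then $SgS\subseteq PU_1$. Hence the displayed sum is at least
$\cov(W,U_1)$.
\end{proof}

For regular $\lambda$, the lemma says that either $|D|\geq\lambda$ or some $Sg$
is not covered by fewer than $\lambda$ left translates of $T$.

\subsection{Labels}

\textbf{From here through Subsection~\ref{Subsection:Size}, we assume that every
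subset of $G$ is neutral.} The next lemma strengthens neutrality from one set to
a partition of a separated set into $\kappa$ pieces.

\begin{lemma}
\label{Lem:Labels}
Suppose $G$ has $\kappa$ labels. Let $U\in\cN$, let $Y\subseteq G$ be
$U$-separated, and let $\ell\colon Y\to\kappa$ be any function. Then there is
$V\in\cN$ such that for all $v\in V$ and $y\in Y$, some $y'\in Y$ satisfies
\[
vy\in y'U \quad\text{and}\quad \ell(y')=\ell(y).
\]
\end{lemma}

\begin{proof}
Choose $W\in\cN$ with $W^4\subseteq U$. There are $W'\in\cN$ and distinct
elements $b_\alpha\in W$, for $\alpha<\kappa$, which form a $W'$-apart set.
Shrinking $W'$, we may assume $W'\subseteq W$. Put
$A=\{yb_{\ell(y)}:y\in Y\}$. By neutrality, there is $V\in\cN$ with
$VY\subseteq YW'$ and $VA\subseteq AW'$.

Fix $v\in V$ and $y\in Y$. There are $y',y''\in Y$ and $w_1,w_2\in W'$ with
\[
vy=y'w_1\quad\text{and}\quad vyb_{\ell(y)}=y''b_{\ell(y'')}w_2.
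\]
It follows that
\[
(y')^{-1}y''=w_1\,b_{\ell(y)}\,w_2^{-1}\,b_{\ell(y'')}^{-1}\in W^4\subseteq U.
\]
Since $Y$ is $U$-separated, $y'=y''$. The last display then reads
$b_{\ell(y')}=w_1b_{\ell(y)}w_2^{-1}$, so apartness gives $\ell(y')=\ell(y)$.
\end{proof}

\begin{corollary}
\label{Cor:Labels}
If $G$ has $\kappa$ labels, then every $X\subseteq G$ with $|X|\leq\kappa$ is
thin.
\end{corollary}

\begin{proof}
Fix $U\in\cN$, and let $Y$ be a maximal $U$-separated subset of $X$. Applying
Lemma~\ref{Lem:Labels} with an injective $\ell$ shows that $Y$ is $U$-thin. As
$X\subseteq YU$, the set $X$ is $U^3$-thin by \eqref{Eq:Fatten}.
\end{proof}

\section{Well-founded certificates}
\label{Section:Trees}

We turn to the second side of the dichotomy. On a first reading one can take
$\theta=1$ below. The general statement is needed only at singular cardinals.

\begin{prop}
\label{Prop:Trees}
Suppose $G$ has $\theta$ labels, and let $(S,T)$ be admissible. For each
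$j<\theta$, let $g_j\in G$ and let $\lambda_j$ be an infinite cardinal such that
\[
\sum_{i<j}\lambda_i<\lambda_j\leq\cov(Sg_j,T).
\]
Then every $X\subseteq G$ with $|X|\leq\sum_{j<\theta}\lambda_j$ is $S^3$-thin.
\end{prop}

\begin{proof}
We may assume that $X\neq\emptyset$. Write
$X=\{x_{j,\alpha}:j<\theta,\ \alpha<\lambda_j\}$, allowing repetitions. The set
$\{g_j:j<\theta\}$ is thin by Corollary~\ref{Cor:Labels}, so we can fix
$E\in\cN$ with
\begin{equation}
\label{Eq:E}
E\subseteq S\quad\text{and}\quad Eg_j\subseteq g_jS\ \text{ for all } j<\theta.
\end{equation}

\noindent
\emph{The forest.} For $j<\theta$, put
\[
N_j=\{(j,\alpha_0,\dots,\alpha_n):n<\omega,\
\lambda_j>\alpha_0>\dots>\alpha_n\},
\]
and let $N=\bigcup_jN_j$. We call the members of $N$ \emph{nodes}, and those
with $n=0$ \emph{roots}. The \emph{rank} $\rho(s)$ of a node $s$ is its last
entry. If $s$ is not a root, its \emph{parent} $s^-$ is obtained by deleting the
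last entry. A node $s$ has exactly one child of each rank below $\rho(s)$, and
no other children. A root in $N_j$ is determined by its rank.

We have $|N_j|=\lambda_j$. Enumerate $N_j$ in type $\lambda_j$, and before each
node insert those of its finitely many ancestors which have not yet been listed,
shortest first. After deleting repetitions, we have a well-order of $N_j$ in
which parents precede children and every node has fewer than $\lambda_j$
predecessors. Well-order $N$ by placing $N_i$ before $N_j$ when $i<j$. Since
$\sum_{i<j}\lambda_i<\lambda_j$, each $s\in N_j$ still has fewer than
$\lambda_j$ predecessors.
\vspace{2mm}

\noindent
\emph{Drawing the forest in $G$.} By recursion along this order, we choose
$y_s,c_s\in G$ for each $s\in N$. One should picture $c_s$ as the position of the
node $s$, and $y_s$ as a code for the edge which arrives at it. Given $s\in N_j$,
put
\[
a_s=\begin{cases}
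x_{j,\alpha}&\text{if $s$ is the root }(j,\alpha),\\
c_{s^-}&\text{otherwise.}
\end{cases}
\]
The set $a_sSg_j$ cannot be covered by fewer than $\lambda_j$ left translates of
$T$. Hence we can arrange that
\begin{equation}
\label{Eq:Choice}
y_s\in a_sS,\qquad c_s=y_sg_j,\qquad
c_s\notin c_rT\cup y_rg_jT\ \text{ for all $r$ preceding $s$.}
\end{equation}
In particular,
\begin{equation}
\label{Eq:Sep}
c_s\in c_rS^4\ \text{ implies }\ s=r.
\end{equation}
Moreover, if $r$ precedes $s\in N_j$ and $y_s\in y_rE$, then \eqref{Eq:E} gives
$c_s\in y_rg_jS\subseteq y_rg_jT$, contrary to \eqref{Eq:Choice}. So the points
$y_s$ are distinct and form an $E$-separated set.

Label $y_s$ by the index $j$ with $s\in N_j$. Apply Lemma~\ref{Lem:Labels} once
to $\{y_s:s\text{ a root}\}$ and once to $\{y_s:s\text{ not a root}\}$, and
intersect the two neighborhoods. We obtain $V\in\cN$ and, for each $v\in V$, a
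map $\phi_v\colon N\to N$ which sends each $N_j$ into itself, roots to roots,
and non-roots to non-roots, and which satisfies
\begin{equation}
\label{Eq:Edge}
vy_s\in y_{\phi_v(s)}E\quad\text{for all } s\in N.
\end{equation}
If $s\in N_j$, then multiplying on the right by $g_j$ and using \eqref{Eq:E}
gives
\begin{equation}
\label{Eq:Vertex}
vc_s\in c_{\phi_v(s)}S.
\end{equation}

\begin{claim}
For $v\in V$ and $s\in N$, we have $\rho(\phi_v(s))\geq\rho(s)$.
\end{claim}

\begin{proof}[Proof of claim]
Write $\phi=\phi_v$. We first check that $\phi(t^-)=\phi(t)^-$ for every
non-root $t$. By \eqref{Eq:Choice} and \eqref{Eq:Edge},
\[
vc_{t^-}\in vy_tS\subseteq y_{\phi(t)}ES\subseteq c_{\phi(t)^-}S^3.
\]
By \eqref{Eq:Vertex}, we also have $vc_{t^-}\in c_{\phi(t^-)}S$. Hence
$c_{\phi(t^-)}\in c_{\phi(t)^-}S^4$, and \eqref{Eq:Sep} applies.

Now argue by induction on $\rho(s)$. Given $\beta<\rho(s)$, let $t$ be the child
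of $s$ of rank $\beta$. Then $\phi(t)$ is a child of $\phi(s)$, so
$\rho(\phi(s))>\rho(\phi(t))\geq\beta$.
\end{proof}

Fix $v\in V$ and a root $s=(j,\alpha)$. Put $s'=\phi_v(s)$ and
$s''=\phi_{v^{-1}}(s')$; the latter is defined because $V$ is symmetric. Two
applications of \eqref{Eq:Vertex} give
$c_s\in v^{-1}c_{s'}S\subseteq c_{s''}S^2$, so $s''=s$ by \eqref{Eq:Sep}. The
claim now yields $\rho(s)\leq\rho(s')\leq\rho(s)$. As $s$ and $s'$ are roots in
$N_j$, we conclude that $s'=s$. Finally,
\[
vx_{j,\alpha}\in vy_sS\subseteq y_sES\subseteq x_{j,\alpha}S^3.
\]
Thus $Vx\subseteq xS^3$ for every $x\in X$.
\end{proof}

\section{Itzkowitz's problem}
\label{Section:Main}

\subsection{Thin sets of a given size}
\label{Subsection:Size}

We now combine the two constructions. Recall the standing assumption that every
subset of $G$ is neutral.

\begin{theorem}
\label{Thm:Size}
If $\lambda$ is an infinite cardinal and $G$ is locally $\lambda$-large, then
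every $X\subseteq G$ with $|X|\leq\lambda$ is thin.
\end{theorem}

\begin{proof}
If $G$ has $\lambda$ labels, we are done by Corollary~\ref{Cor:Labels}. So we
may fix $W_0\in\cN$ all of whose apart subsets have size less than $\lambda$. We
show that $X$ is $U^3$-thin for all sufficiently small $U\in\cN$.
\vspace{2mm}

\noindent
\emph{Case 1: for every $U\in\cN$, there are an admissible $(S,T)$ with
$S\subseteq U$ and $g\in G$ with $\cov(Sg,T)\geq\lambda$.} Apply
Proposition~\ref{Prop:Trees} with $\theta=1$, $g_0=g$, and $\lambda_0=\lambda$.
\vspace{2mm}

\noindent
\emph{Case 2: otherwise.} Then there is $U_0\in\cN$ such that
\begin{equation}
\label{Eq:Small}
\cov(Sg,T)<\lambda\quad\text{for all $g\in G$ and all admissible $(S,T)$ with }
S\subseteq U_0.
\end{equation}
Put $\theta=\cf(\lambda)$. Given any $W\in\cN$, apply Lemma~\ref{Lem:Dichotomy}
to $W$ and $U_0$. By \eqref{Eq:Small}, each term of the resulting sum is less
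than $\lambda$, so the sum has at least $\theta$ terms. Therefore $G$ has
$\theta$ labels. By the choice of $W_0$ we have $\theta<\lambda$, so $\lambda$
is singular.

Fix $U\in\cN$ with $U\subseteq U_0$, and apply Lemma~\ref{Lem:Dichotomy} to $W_0$
and $U$ to obtain $(S,T)$ and $D$. This time $|D|<\lambda$. Since the cardinals
$\cov(Sg,T)$, for $g\in D$, are below $\lambda$ and have sum at least $\lambda$,
they are cofinal in $\lambda$. A sum of fewer than $\theta$ cardinals below
$\lambda$ is below $\lambda$. So we can recursively choose $g_j\in D$, for
$j<\theta$, such that the cardinals $\lambda_j:=\cov(Sg_j,T)$ are infinite, are
cofinal in $\lambda$, and satisfy $\sum_{i<j}\lambda_i<\lambda_j$. By
Proposition~\ref{Prop:Trees}, $X$ is $S^3$-thin, hence $U^3$-thin.
\end{proof}

\subsection{The main theorem}

\begin{theorem}
\label{Thm:Main}
For any topological group $G$, the following are equivalent.
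\begin{enumerate}[label=\normalfont(\arabic*)]
\item $G$ is SIN.
\item Every left uniformly continuous function $G\to\mathbb{R}$ is right
uniformly continuous.
\item $G$ is functionally balanced.
\item Every subset of $G$ is neutral.
\item The action of $G$ on $\sa(G)$ by right translations is jointly continuous.
\item The canonical map from $\sa(G)$ to the Roelcke compactification of $G$ is
a homeomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)\Rightarrow(3)$: Clear.
\vspace{2mm}

\noindent
$(3)\Rightarrow(4)$: This is Fact~\ref{Fact:Neutral}.
\vspace{2mm}

\noindent
$(4)\Rightarrow(1)$: Let $\nu$ be the least infinite cardinal such that $G$ is
not locally $\nu$-large; it exists because $\cov(W,U)\leq|G|$ always. Fix
$V_0\in\cN$ with $\cov(V_0,U)<\nu$ for every $U\in\cN$. Every subset of $G$ of
size less than $\nu$ is thin. For finite sets this is automatic, and for
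infinite sets it follows from Theorem~\ref{Thm:Size} and the minimality of
$\nu$.

Given $U\in\cN$, we have $V_0\subseteq PU$ for some $P$ with $|P|<\nu$, so $V_0$
is $U^3$-thin by \eqref{Eq:Fatten}. Hence $V_0$ is thin, and $G$ is SIN by
Lemma~\ref{Lem:Local}.
\vspace{2mm}

\noindent
$(3)\Leftrightarrow(5)\Leftrightarrow(6)$: An action by homeomorphisms of a
compact space is jointly continuous iff each continuous function on the space
has a norm-continuous orbit map. So (5) says that every bounded right uniformly
continuous function is left uniformly continuous. By Gelfand duality, (6) says
the same. Composing with inversion turns this statement into (3).
\end{proof}

The definition of functional balance quantifies over all functions on $G$, so it
is $\Pi_1$ on its face. The theorem provides a bounded definition.

\begin{corollary}
Functional balance of a topological group, presented by a neighborhood base at
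the identity, is absolute between transitive models of ZFC. The class of
functionally balanced groups is closed under subgroups and arbitrary products.
\end{corollary}

\begin{proof}
Being SIN is expressed with quantifiers ranging only over the group and the
base, and it passes to subgroups and products.
\end{proof}

\begin{remark}
To show that $G$ is $U$-thin, we used neutrality at neighborhoods much smaller
than $U$. This cannot be avoided. Topologize $G=\mathrm{Sym}(\omega)$ by taking
the setwise stabilizers of subsets of $\omega$ as a subbase at $e_G$, and let
$U$ be the stabilizer of $0$. For every $A\subseteq G$, the stabilizer $V$ of
the set $\{a(0):a\in A\}$ satisfies $VA\subseteq AU$. However, $G$ is not
discrete and the conjugates of $U$ intersect trivially, so $G$ is not $U$-thin.
\end{remark}

\section{Oscillation stability}
\label{Section:Osc}

In this section $G$ is again arbitrary, and $\wh G$ denotes its completion in the
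left uniformity. Right translation by any $y\in G$ extends continuously to
$\wh G$. So does each $d_\sigma$, and we have
$d_\sigma(\xi x,\xi y)=d_\sigma(x,y)$ for $\xi\in\wh G$ and $x,y\in G$. Following
\cite{KPT}, $G$ is \emph{oscillation stable} if for every bounded uniformly
continuous $f\colon\wh G\to\mathbb{R}$ and every $\epsilon>0$, there is
$\xi\in\wh G$ with $\mathrm{diam}(f[\xi G])<\epsilon$.

The first case of the proof below uses a version of Sierpi\'nski's coloring, as
does Hjorth's argument. The recursion in the second case is similar to those in
\cite{Pachl}.

\begin{theorem}
\label{Thm:Osc}
Suppose $G$ is non-trivial and that for some $n<\omega$ we have
$\cov(G,U)\leq\aleph_n$ for all $U\in\cN$. Then $G$ is not oscillation stable.
This applies whenever $G$ has a dense subset of size less than $\aleph_\omega$.
\end{theorem}

\begin{proof}
If $G$ is precompact, then $\wh G$ is a compact group and every $\xi G$ is dense
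in it, so any non-constant continuous $f$ is a witness. Otherwise, the cardinals
$\cov(G,U)$ have a maximum $\kappa$, which is infinite and regular. Choose
$\sigma$ with $\cov(G,\rmB_\sigma(100))=\kappa$. Write $d=d_\sigma$,
$S=\rmB_\sigma(1)$, and $T=\rmB_\sigma(20)$. Fix $p_\alpha\in G$, for
$\alpha<\kappa$, such that every point of $\wh G$ is at distance less than $1$
from some $p_\alpha$. We find a bounded uniformly continuous $f$ which takes both
values $0$ and $1$ on every $\xi G$.
\vspace{2mm}

\noindent
\emph{Case 1: $\cov(Sg,T)=\kappa$ for some $g\in G$.} For $x\in\wh G$, let $r(x)$
be the least $\alpha$ with $d(x,p_\alpha)<5$. Put
\begin{align*}
A_0&=\{x\in\wh G:\exists\alpha\ (d(x,p_\alpha)<2\text{ and }
d(xg,p_\beta)\geq 10\text{ for all }\beta\leq\alpha)\},\\
A_1&=\{x\in\wh G:r(xg)\leq r(x)\},
\end{align*}
and let $d'(x,x')=\max\{d(x,x'),d(xg,x'g)\}$. If $\alpha$ witnesses $x\in A_0$
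and $d'(x,x')<1$, then $r(x')\leq\alpha<r(x'g)$. So
$f=\min\{1,d'(\cdot,A_0)\}$ equals $i$ on $A_i$.

Fix $\xi\in\wh G$. The ordinals $r(\xi g^{-k})$, for $k<\omega$, cannot decrease
strictly, so $\xi G$ meets $A_1$. Now choose $\alpha$ with $d(\xi,p_\alpha)<1$.
Suppose that for every $s\in S$ there were $\beta\leq\alpha$ with
$d(\xi sg,p_\beta)<10$. Then $Sg$ would be a union of fewer than $\kappa$ sets
whose points are at mutual distance less than $20$, contradicting
$\cov(Sg,T)=\kappa$. Hence $\xi s\in A_0$ for some $s\in S$.
\vspace{2mm}

\noindent
\emph{Case 2: $\cov(Sg,T)<\kappa$ for all $g\in G$.} By a recursion of length
$\kappa$, we choose $y_{\alpha,i}\in G$, for $\alpha<\kappa$ and $i<2$, so that
the sets $Z_{\alpha,i}=p_\alpha Sy_{\alpha,i}$ are at pairwise distance at least
$1$. At each stage, the regularity of $\kappa$ gives $P\subseteq G$ with
$|P|<\kappa$ such that the sets already chosen lie in $PT$. Any
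\[
y_{\alpha,i}\notin Sp_\alpha^{-1}P\,\rmB_\sigma(21)
\]
will do. By the case assumption and regularity, this excluded set is covered by
fewer than $\kappa$ left translates of $\rmB_\sigma(41)$, so it is not all of
$G$.

Let $f=\min\{1,d(\cdot,\bigcup_\alpha Z_{\alpha,0})\}$. Given $\xi\in\wh G$,
choose $\alpha$ with $d(\xi,p_\alpha)<1$. Then $\xi$ lies in the closure of
$p_\alpha S$. So $\xi y_{\alpha,i}$ lies in the closure of $Z_{\alpha,i}$, and
$f(\xi y_{\alpha,i})=i$.
\end{proof}

In Theorem~\ref{Thm:Main} we were free to pass to finer scales, where there is
more room. The proof of Theorem~\ref{Thm:Osc} instead needs a single covering
number to serve at several scales. It gives no information about the following.

\begin{question}
Can a group $G$ be oscillation stable if the covering numbers $\cov(G,U)$ have
supremum $\aleph_\omega$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BZ} G. Basso and A. Zucker, \emph{Topological groups with tractable
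minimal dynamics}, arXiv:2412.05659.

\bibitem{BB} A. Bouziad and A. Bareche, \emph{Itzkowitz's problem for groups of
finite exponent}, preprint, 2016.

\bibitem{BT} A. Bouziad and J.-P. Troallic, \emph{Left and right uniform
structures on functionally balanced groups}, Topology Appl. \textbf{153} (2006).

\bibitem{BT_Problems} A. Bouziad and J.-P. Troallic, \emph{Problems about the
uniform structures of topological groups}, in: Open Problems in Topology II
(E. Pearl, ed.), Elsevier, 2007.

\bibitem{Hjorth} G. Hjorth, \emph{An oscillation theorem for groups of
isometries}, Geom. Funct. Anal. \textbf{18} (2008).

\bibitem{Itz} G. Itzkowitz, \emph{Uniform structure in topological groups},
Proc. Amer. Math. Soc. \textbf{57} (1976).

\bibitem{KPT} A. S. Kechris, V. G. Pestov, and S. Todor\v{c}evi\'c,
\emph{Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism
groups}, Geom. Funct. Anal. \textbf{15} (2005), 106--189.

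\bibitem{MNP} M. Megrelishvili, P. Nickolas, and V. Pestov, \emph{Uniformities
and uniformly continuous functions on locally connected groups}, Bull. Austral.
Math. Soc. \textbf{56} (1997).

\bibitem{Melleray} J. Melleray, \emph{A note on Hjorth's oscillation theorem},
J. Symbolic Logic \textbf{75} (2010).

\bibitem{Milnes} P. Milnes, \emph{Uniformity and uniformly continuous functions
for locally compact groups}, Proc. Amer. Math. Soc. \textbf{109} (1990).

\bibitem{Pachl} J. Pachl, \emph{Ambitable topological groups}, Topology Appl.
\textbf{156} (2009).

\bibitem{Protasov} I. V. Protasov, \emph{Functionally balanced groups}, Math.
Notes \textbf{49} (1991).

\bibitem{PS} I. V. Protasov and A. Saryev, \emph{The semigroup of closed subsets
of a topological group}, Izv. Akad. Nauk Turkmen. SSR (1988).

\bibitem{RD} W. Roelcke and S. Dierolf, \emph{Uniform structures on topological
groups and their quotients}, McGraw-Hill, 1981.

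\bibitem{Troallic} J.-P. Troallic, \emph{Sequential criteria for equicontinuity
and uniformities on topological groups}, Topology Appl. \textbf{68} (1996).

\bibitem{VPH} P. Vop\v{e}nka, A. Pultr, and Z. Hedrl\'in, \emph{A rigid relation
exists on any set}, Comment. Math. Univ. Carolinae \textbf{6} (1965).

\end{thebibliography}

\end{document}
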